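\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\Piv}{\mathrm{Piv}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\nlra}{\nleftrightarrow}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{On the supercritical phase of voter model percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For $d\ge3$, the extremal stationary measures $\mu_\alpha$ of the voter model with range $R$ on $\Z^d$ define a site percolation model with non-summable correlations. We describe its whole supercritical phase, for every $d\geq3$ and $R\ge1$. At any density $\alpha>\alpha_c$, a box of size $n$ contains a unique macroscopic cluster except with probability $e^{-cn}$ if $d\ge4$, and $e^{-cn/\log n}$ if $d=3$. The radius of a finite cluster obeys the same bounds, and there is percolation in thick two-dimensional slabs. It follows that the percolation probability is smooth above $\alpha_c$, and that the infinite cluster is unique and satisfies a shape theorem and a quenched invariance principle. The proof relies on a differential inequality between truncations of the dual process, and on a bound of capacity order for the joint occurrence of local events under $\mu_\alpha$.
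\end{abstract}

\section{Introduction}
Fix $d\ge3$ and $R\ge1$, and let $p(x,\cdot)$ be the uniform distribution on $\{y\in\Z^d:0<|x-y|_1\le R\}$. The \emph{voter model} with range $R$ is the Markov process $(\xi_t)$ on $\{0,1\}^{\Z^d}$ with pregenerator
\[
(\mathcal Lf)(\xi)=\sum_{x,y}p(x,y)\big(f(\xi^{y\to x})-f(\xi)\big),
\]
where $\xi^{y\to x}$ is obtained from $\xi$ by letting $x$ copy the opinion of $y$. See \cite{Li85} for background. The extremal stationary distributions form a family $(\mu_\alpha)_{\alpha\in[0,1]}$. To sample $\mu_\alpha$, one runs coalescing random walks from all sites and gives each coalescence class an independent Bernoulli($\alpha$) opinion. These measures are mixing, positively associated and stochastically increasing in $\alpha$. For $0<\alpha<1$ their covariances are of order $|x-y|^{2-d}$.

Call a site \emph{open} if its opinion is 1, and consider nearest-neighbor clusters of open sites. Set
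\[
\theta(\alpha)=\mu_\alpha(0\lra\infty),\qquad \alpha_c=\inf\{\alpha:\theta(\alpha)>0\}.
\]
This model was proposed in \cite{LS86,BLM87} as an example of strongly correlated percolation. R\'ath and Valesin proved that $0<\alpha_c<1$ if $d\ge5$ or $R$ is large \cite{RV15}, and that $\alpha_c$ tends to the Bernoulli site threshold as $R\to\infty$ \cite{RV17}. Astoquillca, Severo, Szab\'o and Valesin \cite{ASSV} obtained the same limit for the model with fast stirring. These works control the infinite cluster when $\alpha$ is close to 1, or when the field is close to a product measure. They give no information on its geometry at a general $\alpha>\alpha_c$.

For Bernoulli percolation, such information comes from the theorem of Grimmett and Marstrand \cite{GM90}; see \cite{DERST} for a recent extension to transitive graphs. Counterparts are known for the Gaussian free field \cite{DGRS,GRS22} and for the vacant set of random interlacements \cite{DGRST,GRS25}. We prove one for the voter model.

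Let $B(n)=[-n,n]^d\cap\Z^d$, and measure distances in the $\ell^\infty$-norm. The \emph{local uniqueness} event $\cU(n)$ says that the configuration restricted to $B(2n)$ has a cluster which meets $B(n/2)$, has diameter at least $2n$, and contains every site of $B(n)$ that is connected to distance $n/(20d)$. Put
\[
\psi(n)=n\quad\text{if }d\ge4,\qquad \psi(n)=n/\log n\quad\text{if }d=3.
\]

\begin{theorem}\label{thm:main}
Let $d\ge3$, $R\ge1$ and $a\in(\alpha_c,1]$. There are $c,C>0$ such that
\begin{equation}\label{eq:main}
\mu_\alpha(\cU(n))\ge1-Ce^{-c\psi(n)}\qquad\text{for all }\alpha\in[a,1],\ n\ge2.
\end{equation}
Moreover, for some $k$, the slab $\Z^2\times[-k,k]^{d-2}$ contains an infinite cluster $\mu_a$-almost surely.
\end{theorem}

\begin{corollary}\label{cor:main}
Let $d\ge3$, $R\ge1$ and $\alpha\in(\alpha_c,1)$.
\begin{enumerate}
\item[(i)] Almost surely there is exactly one infinite cluster. The probability that the cluster of the origin is finite and reaches distance $n$ is at most $Ce^{-c\psi(n)}$.
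\item[(ii)] The function $\theta$ is infinitely differentiable on $(\alpha_c,1)$.
\item[(iii)] For almost every configuration in which $0\lra\infty$, the rescaled balls of the graph distance on the infinite cluster converge to a deterministic convex shape. Also, the rescaled random walk on that cluster converges to a non-degenerate Brownian motion.
\end{enumerate}
\end{corollary}

The rate $\psi$ is the one known to be exact for the free field \cite{GRS22}; we do not prove matching lower bounds. We also do not decide whether $0<\alpha_c<1$ in the cases left open by \cite{RV15}, and the proofs do not need this.

The usual methods do not apply directly. The measure $\mu_\alpha$, $\alpha<1$, dominates no non-trivial product measure \cite{ST17}, and no spatial Markov property is available. Raising $\alpha$ recolors infinite classes, so it provides no local sprinkling. We proceed as follows.

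First, we truncate the dual process at a time scale $T$, and show that changing $T$ can be compensated by a small change of $\alpha$ (Proposition \ref{prop:diff}). This gives a sprinkled decoupling inequality for $\mu_\alpha$. Second, either large boxes are very likely to be connected far away, or the errors in this comparison can be absorbed. In the latter case, a Grimmett--Marstrand argument at fixed $T$ leads to a contradiction. The absorption rests on Lemma \ref{lem:glue}, which bounds the pivotality of a region by a conditional variance. Third, we merge large clusters into a giant one. Finally, we condition on the recent past of the voter model. This removes the sprinkling and gives the rate $\psi$ (Lemma \ref{lem:joint}).

Several ideas are borrowed. The interpolation scheme and the dichotomy follow \cite{DGRS}; Lemma \ref{lem:glue} takes the place of the bridging lemma of that paper. The color of a walker given the other walkers is also estimated in \cite{SZ}. The reflection argument of Lemma \ref{lem:twopoint} is Cerf's \cite{Ce15}. Section \ref{ss:exist} adapts \cite{GM90}, with corridors as in \cite{CMT}, and Section \ref{ss:giant} is in the spirit of \cite{BT17}. The density events of Section \ref{ss:unique} come from \cite{DRS14}. Our coarse-graining of paths is a variant of those in \cite{Ra15,PT15,GRS22}, and the splitting into a coarse density and conditionally independent local events parallels \cite{GRS22}.

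\section{Notation and preliminary results}

\subsection{Notation for sets, paths and configurations}
We write $|x|$ for the $\ell^\infty$-norm, $B(x,r)$ and $S(x,r)$ for its balls and spheres, and $S(r)=S(0,r)$. \emph{Paths} take nearest-neighbor steps, and \emph{$*$-paths} take steps of $\ell^\infty$-length one. We identify $\xi$ with its set of open sites. We write $U\lra W$ in $D$ if some path in $\xi\cap D$ starts in $U$ and ends in $W$. An event is \emph{local}, with \emph{support} $\Gamma$, if it depends only on the finite set $\Gamma$. Densities outside $[0,1]$ are replaced by the nearest endpoint. Constants $c,C>0$ may depend on $d$, $R$ and the parameters fixed in the argument at hand.

\subsection{Coalescing random walks with mutations}
Let $\gamma=1/200$. For a real number $T$, always assumed large, set
\[
\tau=T^{1+\gamma},\quad L=\lceil T^2\rceil,\quad \rho=T^{\gamma/2},\quad \delta_T=T^{-1/20},\quad \kappa_T(t)=\Big(\frac1T-\frac1t\Big)_+ .
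\]
In Sections 2.2--2.4, time runs into the past. Each site $x$ carries an independent \emph{column} $\omega_x$, made of arrows and marks. The \emph{arrows} form a rate one Poisson process on $[0,\tau]$, and each points to $y$ with probability $p(x,y)$. The \emph{marks} form a Poisson process of intensity $\kappa_T$ on $[0,\tau]$, with one more mark at time $\tau$. Each mark has an independent Bernoulli($\alpha$) color.

The \emph{trajectory} $Y^{x,t}$ starts from $x$ at time $t$ and follows the arrows until time $\tau$. The first mark it meets is the \emph{root} of $(x,t)$, and the part up to the root is the \emph{lineage} of $(x,t)$. Let $\zeta(x,t)$ be the color of the root, and let $\nu_{\alpha,T}$ be the law of $\xi=\zeta(\cdot,0)$. There are no marks before time $T$, so $\nu_{\alpha,T}$ converges weakly to $\nu_{\alpha,\infty}:=\mu_\alpha$ as $T\to\infty$. We sometimes let the colors in $\omega_x$ have a site-dependent density $\alpha(x)$.

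A site $y$ is \emph{fast} if some trajectory $Y^{y,t}$ makes at least $3\tau$ jumps. This depends only on the columns in $B(y,L)$. Summing over the first arrow gives
\[
\P(y\text{ is fast})\le\tau\,\P(\mathrm{Poisson}(\tau)\ge3\tau-1)\le e^{-\tau}.
\]
If $B(y,L)$ has no fast site, then every trajectory that visits $y$ makes fewer than $3\tau$ jumps in total, and stays in $B(y,L)$. If $G$ has support $\Gamma$, then the event that $G$ occurs and $\Gamma$ has no fast site depends only on the columns within distance $L$ of $\Gamma$. Hence, if $V$ contains these columns,
\begin{equation}\label{eq:cond}
\P(G\mid\omega_{V^c})\ge\P(G)-|\Gamma|e^{-\tau}.
\end{equation}

\begin{lemma}\label{lem:class}
Let $Z=\{Y^{x,0}_T:x\in\Z^d\}$ and $N(y)=|\{z\in Z:Y^{z,T}_\tau=y\}|$. Then $\P(N(y)>T^{3\gamma})\le3e^{-T^\gamma/2}$.
\end{lemma}
\begin{proof}
The sets $W_s=\{z:Y_\tau^{z,\tau-s}=y\}$ evolve as a voter model started from $\{y\}$. Their size jumps by $+1$ and by $-1$ at equal rates, which are at most $|W_s|$. Therefore $(1+\frac1{1+s})^{|W_s|}$ is a supermartingale, and $\P(|W_{\tau-T}|>T^{1+2\gamma})\le2e^{-T^\gamma/2}$.

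The set $Z$ is independent of $W_{\tau-T}$, and $\P(z\in Z)\le C/T$; see \cite{BG80}, and \cite{BK02} for general kernels. We claim that $\P(F\subseteq Z)\le(C/T)^{|F|}$ for finite $F$. Indeed, $z\in Z$ means that the set of descendants of $(z,T)$ survives until time 0. These sets are disjoint. Their conditional survival probabilities are martingales, and an arrow changes at most two of them, in opposite directions. So their product is a supermartingale, which proves the claim.

Thus, if $|W_{\tau-T}|\le T^{1+2\gamma}$, the conditional probability that $N(y)\ge k$ is at most $(CT^{2\gamma})^k/k!$. Take $k=\lceil T^{3\gamma}\rceil$.
\end{proof}

\begin{lemma}\label{lem:fkg}
For finite $V$, the law of $\xi$ given $\omega_{V^c}$ is positively associated. So is $\nu_{\alpha,T}$.
\end{lemma}
\begin{proof}
Read time from $\tau$ down to 0. Replace the arrows out of each $x\in V$ by two independent copies. An arrow to $y$ sets $\zeta(x)$ to $\zeta(x)\vee\zeta(y)$ in the first copy, and to $\zeta(x)\wedge\zeta(y)$ in the second. This does not change the flip rates, hence the conditional law of $\xi$.

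All updates are monotone maps. So $\xi$ is now increasing in the first copy, the Poisson marks of color 1 and the colors at time $\tau$. It is decreasing in the second copy and the Poisson marks of color 0. The Harris--FKG inequality for Poisson processes \cite{LP17} gives the first claim. For the second, let $V\uparrow\Z^d$.
\end{proof}

\subsection{Pivotality and influences}
Fix an increasing local event $E$ with support $\Gamma$, and let $\Phi=\P(E)$. For $D\subseteq\Z^d$ set
\[
\Piv(D)=\{\xi\cup D\in E,\ \xi\setminus D\notin E\}.
\]
This event increases with $D$. Let $D(x,t)$ be the set of $y$ such that the lineage of $(y,0)$ contains $(x,t)$. We call $(x,t)$ \emph{pivotal} if $\Piv(x,t):=\Piv(D(x,t))$ occurs. The root of a pivotal point is pivotal. Define
\[
J_x=\E[\text{number of pivotal marks in }\omega_x],\qquad I_x=\E[\mathrm{Var}(\one_E\mid\omega_{\{x\}^c})].
\]
By Russo's formula, $J_x=\partial\Phi/\partial\alpha(x)$.

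\begin{lemma}\label{lem:glue}
Let $V$ be finite, and let $G$ be an event with $\P(G\mid\omega_{V^c})\ge q>0$ almost surely. Let $E'$ be increasing. Suppose that either
\begin{enumerate}
\item[(a)] $G$ is increasing and $E'\cap G\subseteq E\subseteq E'$, or
\item[(b)] $G$ is decreasing and $E\cap G\subseteq E'\subseteq E$.
\end{enumerate}
Then $\P(E\triangle E')\le q^{-1}\sum_{x\in V}I_x$.
\end{lemma}
\begin{proof}
In case (a), let $f$ and $f'$ be the probabilities of $E$ and $E'$ given $\omega_{V^c}$. Lemma \ref{lem:fkg} gives $f\ge qf'$. Hence
\[
f'-f\le f'(1-f)\le q^{-1}f(1-f)=q^{-1}\mathrm{Var}(\one_E\mid\omega_{V^c}).
\]
Take expectations and apply the Efron--Stein inequality. Case (b) is the same argument for $E^c$ and $(E')^c$.
\end{proof}

Let $z_x$ be a point of $L\Z^d$ nearest to $x$. An \emph{animal} is a finite subset of $L\Z^d$ that is connected by steps of length at most $11L$. At most $C^j$ animals of size $j$ contain a given point. For an animal $A$, let $\bar A=\bigcup_{z\in A}B(z,10L)$. Our error terms are
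\begin{equation}\label{eq:err}
\cE_x=\sum_{A\ni z_x}e^{-\rho|A|}\,\P(\Piv(\bar A)),\qquad \cE=\sum_x\cE_x\le CL^d|\Gamma|e^{-\rho}.
\end{equation}

Call $z\in L\Z^d$ \emph{busy} if $B(z,L)$ has a fast site. This depends only on $\omega_{B(z,2L)}$, so $j$ given points are all busy with probability at most $e^{-c\tau j}$. Let $A_x$ be the component of $z_x$, for steps of length at most $11L$, in the set formed by $z_x$ and the busy points. Then $\P(|A_x|\ge j)\le e^{-j}$ for $j\ge2$.

\begin{lemma}\label{lem:local}
Trajectories started outside $\bar A_x$ stay at distance more than $8L$ from $A_x$. Trajectories started at $x$ stay within distance $3L$ of $A_x$. If $H$ depends only on $\omega_{B(x,4L)}$, then
\[
\P\big(H\cap\Piv(\bar A_x)\big)\le\max\{\P(H),e^{-2\rho}\}\,e^{\rho}\,\cE_x.
\]
\end{lemma}
\begin{proof}
On $\{A_x=A\}$, no site at distance in $(L,10L]$ from $A$ is fast. Since $R\le L$, the first two claims follow.

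Let $G_A$ be the event that no site at distance in $(9L,10L]$ from $A$ is fast. The event $G_A\cap\Piv(\bar A)$ depends only on columns at distance more than $8L$ from $A$. It is therefore independent of the event that $H$ occurs and all points of $A\setminus\{z_x\}$ are busy. The latter has probability at most $\min\{\P(H),e^{-c\tau(|A|-1)}\}$. Sum over $A$.
\end{proof}

In particular $D(x,t)\subseteq\bar A_x$, so that
\begin{equation}\label{eq:rare}
\P(H\cap\Piv(x,t))\le e^{-\rho}\cE_x\qquad\text{if $H$ depends on $\omega_{B(x,4L)}$ and }\P(H)\le e^{-2\rho}.
\end{equation}

Adding an arrow or a mark at $(x,t)$ can change $\one_E$ only on $\Piv(x,t)$. The Poincar\'e inequality for Poisson processes \cite{LP17} thus gives $I_x\le3\tau\sup_t\P(\Piv(x,t))$. If $x$ is not fast, the root of $(x,t)$ lies in $B(x,L)$. With \eqref{eq:rare}, we obtain
\begin{equation}\label{eq:inf}
I_x\le3\tau\sum_{y\in B(x,L)}J_y+\cE_x .
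\end{equation}

\subsection{A comparison between time horizons}
\begin{proposition}\label{prop:diff}
For all large $T$, all $\alpha\in[0,1]$ and all increasing local $E$, the function $\Phi=\nu_{\alpha,T}(E)$ satisfies
\[
|\partial_T\Phi|\le\tfrac12|\delta_T'|\,\partial_\alpha\Phi+\cE .
\]
\end{proposition}
\begin{proof}
Increasing $T$ removes marks, since $\partial_T\kappa_T(t)=-T^{-2}\one_{t>T}$, and it extends the time interval. The Margulis--Russo formula for Poisson processes gives
\begin{equation}\label{eq:russo}
\begin{aligned}
\partial_T\Phi={}&T^{-2}\sum_x\int_T^\tau\E\big[\one_{\Piv(x,t)}(\zeta(x,t)-\alpha)\big]\,dt\\
&+\frac{d\tau}{dT}\sum_{x,y}p(x,y)\,\E\big[\one_{\Piv(x,\tau)}(\zeta(y,\tau)-\zeta(x,\tau))\big].
\end{aligned}
\end{equation}
Set $K=T^{3\gamma}$, $s=T^{5/6}$ and $u=T^{-1/10}$.

\emph{The color of one lineage given the others.} Fix $x$ and $t\in(T,\tau)$. Reveal all of $\omega$ up to time $t$. Also reveal the lineages, and their colors, of all $(y,t)$ with $y\ne x$ and $D(y,t)\neq\varnothing$. Call the resulting $\sigma$-algebra $\mathcal G$. It determines $\Piv(x,t)$.

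Given $\mathcal G$, the lineage of $(x,t)$ moves as an independent killed random walk until the time $\sigma$ at which it meets a revealed lineage. If it is killed first, we put $\sigma=\infty$, and its color is a fresh Bernoulli($\alpha$) variable. Let $\mathfrak m$ be the root of a revealed lineage, with color $c_{\mathfrak m}$. Let $q_{\mathfrak m}$ be the conditional probability that $t+s<\sigma<\infty$, that the walk makes fewer than $3\tau$ jumps up to time $\sigma$, and that it joins a lineage with root $\mathfrak m$. Set $\Xi=\sum_{\mathfrak m}q_{\mathfrak m}(c_{\mathfrak m}-\alpha)$. As $\P(\mathrm{Poisson}(\tau)\ge3\tau)\le u$,
\begin{equation}\label{eq:split}
\big|\E[\one_{\Piv(x,t)}(\zeta(x,t)-\alpha)]\big|\le\P(\Piv(x,t),\sigma\le t+s)+\E[\one_{\Piv(x,t)}(|\Xi|+u)].
\end{equation}

Let $H_0$ be the event that $B(x,3L)$ has a fast site, or that $N(y)>K$ for some $y\in B(x,2L)$. Off $H_0$, each root with $q_{\mathfrak m}>0$ belongs to at most $K$ revealed lineages, each making fewer than $3\tau$ jumps. The walk can meet a given one of them only when one of the two jumps. The transition probabilities over times at least $s$ are at most $Cs^{-3/2}$. Hence, off $H_0$,
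\[
\max_{\mathfrak m}q_{\mathfrak m}\le CK\tau s^{-3/2}=CT^{-0.23}.
\]
The $q_{\mathfrak m}$ do not depend on the colors, and their sum is at most 1. Hoeffding's inequality gives $\P(H_0^c,|\Xi|>u)\le2\exp(-cT^{0.03})$. Also,
\[
\P(D(x,\tau)\ne\varnothing)\le\E|D(x,\tau)|=\exp\Big(-\int_0^\tau\kappa_T\Big)=T^\gamma e^{1-T^\gamma}.
\]
Define $H_{x,t}=H_0\cup\{|\Xi|>u\}\cup\{D(x,\tau)\neq\varnothing\}$. If $B(x,3L)$ has no fast site, all these events involve only trajectories started in $B(x,3L)$. So $H_{x,t}$ depends only on $\omega_{B(x,4L)}$. By Lemma \ref{lem:class} and the above, $\P(H_{x,t})\le e^{-2\rho}$.

\emph{Summation.} Since $\Piv(x,\tau)\subseteq H_{x,t}$, the bound \eqref{eq:rare} shows that the second line of \eqref{eq:russo} is at most $\cE/2$ in absolute value. So is the total contribution of the events $H_{x,t}$ to the first line, estimated through \eqref{eq:split}.

It remains to consider pivotal points $(x,t)$, $t>T$, at which $H_{x,t}$ fails. Group them by their root, which is a pivotal mark. Those with a given root lie on at most $K$ lineages started at time $T$, so their total length is at most $K\tau$. These lineages merge at fewer than $K$ times, so the points with $\sigma\le t+s$ have total length at most $K^2s$. The expected number of pivotal marks is $\partial_\alpha\Phi$. Therefore
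\[
|\partial_T\Phi|\le T^{-2}(K^2s+2uK\tau)\,\partial_\alpha\Phi+\cE\le3T^{-1.08}\partial_\alpha\Phi+\cE .\qedhere
\]
\end{proof}

Integrating along the curves $T\mapsto(\alpha\pm\delta_T,T)$ and using \eqref{eq:err}, we get, for increasing $E$ with support $\Gamma$,
\begin{equation}\label{eq:compare}
\nu_{\alpha-\delta_T,T}(E)-|\Gamma|e^{-\rho/2}\le\mu_\alpha(E)\le\nu_{\alpha+\delta_T,T}(E)+|\Gamma|e^{-\rho/2}.
\end{equation}

\begin{corollary}\label{cor:decouple}
For large $n$, and increasing events $E_1,E_2$ with supports $\Gamma_1,\Gamma_2$ at distance at least $n$,
\[
\mu_\alpha(E_1\cap E_2)\le\mu_{\alpha+n^{-c}}(E_1)\,\mu_{\alpha+n^{-c}}(E_2)+|\Gamma_1\cup\Gamma_2|e^{-n^c}.
\]
The same holds for decreasing events, with $\alpha-n^{-c}$.
\end{corollary}
\begin{proof}
Take $T=n^{1/3}$. The events $E_i\cap\{\Gamma_i\text{ has no fast site}\}$ are independent. Apply \eqref{eq:compare} to $E_1\cap E_2$, and then to each $E_i$. For decreasing events, exchange the two opinions.
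\end{proof}

\subsection{A bound on the joint occurrence of local events}
Here time runs forward, $\P_\eta$ is the law of the voter model started from $\eta$, and $P_t$ is the random walk semigroup.

Let $\phi$ have finite support, with $|\phi|\le1$. The process $u\mapsto\langle P_{t-u}\phi,\xi_u\rangle$ is a martingale. For each $x$ it jumps by $\pm P_{t-u}\phi(x)$ at rate at most one. Since $e^z\le1+z+z^2$ for $|z|\le1$,
\begin{equation}\label{eq:gauss}
\E_\eta\exp\langle\phi,\xi_t-P_t\eta\rangle\le\exp\int_0^t\|P_u\phi\|_2^2\,du\le\exp\Big(C\sum_{x,y}\frac{|\phi(x)\phi(y)|}{(1+|x-y|)^{d-2}}\Big).
\end{equation}
Starting from a product measure and letting $t\to\infty$, we get the same final bound for $\mu_\alpha(\exp\langle\phi,\xi-\alpha\rangle)$. In particular, under $\P_\eta$ or $\mu_\alpha$, the density in a cube of side $s$ deviates from its mean by more than $\delta$ with probability at most $2\exp(-c\delta^2s^{d-2})$.

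Fix $\delta>0$. For a large integer $\ell$,, let $s=\lceil\ell^{1/(10d)}\rceil$. Call $\eta$ \emph{$\alpha$-regular} if its density is within $\delta$ of $\alpha$ in every cube of side $s$ that meets $B(3\ell)$.

\begin{lemma}\label{lem:quenched}
For large $\ell$, all $\alpha$, all $\alpha$-regular $\eta$ and all increasing $f:\{0,1\}^{B(\ell)}\to[0,1]$,
\[
\mu_{\alpha-3\delta}(f)-e^{-\ell^c}\le\E_\eta f(\xi_{\sqrt\ell})\le\mu_{\alpha+3\delta}(f)+e^{-\ell^c}.
\]
\end{lemma}
\begin{proof}
By symmetry we prove only the lower bound, and we may assume $\alpha>3\delta$. A sample $\eta'$ of the stationary measure $\mu_{\alpha-3\delta}$ is $(\alpha-3\delta)$-regular except with probability $C\ell^de^{-cs}$. Fix such an $\eta'$. Outside $B(3\ell)$, replace $\eta$ by 1 and $\eta'$ by 0. By duality, this changes the laws in $B(\ell)$ at time $\sqrt\ell$ by at most $e^{-\ell}$ in total variation. Now $\eta-\eta'$ has average at least $\delta$ on every cube of side $s$, and hence so does $P_u(\eta-\eta')$.

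Run processes $\xi,\xi'$ from $\eta,\eta'$ with the same $\vee$-arrows and $\wedge$-arrows, as in Lemma \ref{lem:fkg}. Let $a=(\xi-\xi')_+$ and $b=(\xi'-\xi)_+$. Let $\Delta$ be the generator of the walk. The generator of the pair maps $a(x)$ to $\Delta a(x)-k(x)$ and $b(x)$ to $\Delta b(x)-k(x)$, where
\[
k(x)=\sum_yp(x,y)\big(a(x)b(y)+b(x)a(y)\big).
\]
Put $F(u)=\E\sum_xb_u(x)$ and $g_u(x,z)=\E[b_u(x)a_u(z)]$. Then $F(0)\le C\ell^d$ and
\[
-F'(u)=\sum_x\E k_u(x)=2\langle p,g_u\rangle.
\]
It suffices to show that $F(\sqrt\ell)\le e^{-\ell^c}$.

Let $Q_v=e^{v\mathcal A}$ be the symmetric semigroup of two independent walks that are killed when they meet. For $x\ne z$ we have $\partial_ug_u(x,z)\ge\mathcal Ag_u(x,z)-\E k_u(x)-\E k_u(z)$. The row and column sums of $Q_vp$ are at most 1. Duhamel's formula therefore gives
\[
-F'(u+v)\ge2\langle Q_vp,g_u\rangle-4\big(F(u)-F(u+v)\big).
\]
Now $2\int_0^{s^2}Q_vp(x,z)\,dv$ is the probability that walks from $x$ and $z$ meet by time $s^2$. For $0<|x-z|\le s$ it is at least $cs^{-d}$. Integrating in $v$,
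\[
F(u)-F(u+s^2)\ge cs^{-d-2}\sum_{|x-z|\le s}g_u(x,z).
\]

By concentration, a given cube of side $s$ has a site with $a_u=1$ except with probability $4e^{-cs}$. Also $\E b_u\le P_ub_0$, so for $u\le\sqrt\ell$ the sites outside $B(4\ell)$ contribute at most $e^{-\ell}$ to $F(u)$. The last sum is thus at least $F(u)-C\ell^de^{-cs}$. Iterating,
\[
F(\sqrt\ell)\le C\ell^d\big(\exp(-c\sqrt\ell/s^{d+4})+e^{-cs}\big).\qedhere
\]
\end{proof}

For finite $X\subseteq\Z^d$, let $g(X)=\max_{x\in X}\sum_{y\in X\setminus\{x\}}|x-y|^{2-d}$. The event in the next lemma need not be monotone.

\begin{lemma}\label{lem:joint}
Let $\ell$ be large, $t\le\sqrt\ell+1$ and $\epsilon\ge e^{-\ell}$. Let $F$ be an event with support $B(\ell)$, such that $\P_\eta(\xi_t\in F)\le\epsilon$ for all $\alpha$-regular $\eta$. Let $r\in[\ell/10,\ell]$ be an integer, and let $F_x$ be the translate of $F$ by $rx$. Then, for finite $X$,
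\[
\mu_\alpha\Big(\bigcap_{x\in X}F_x\Big)\le(2\epsilon)^{c|X|}+(C\ell^d)^{|X|}\exp\Big(-\frac{c|X|}{\ell^{2-d}g(X)+s^{2-d}}\Big).
\]
\end{lemma}
\begin{proof}
Assume $\epsilon\le1/2$. Keep $k\ge c|X|$ of the points $rx$, at mutual distances at least $10\ell$. Start from $\eta\sim\mu_\alpha$ and run the model for time $t$.

Enlarge $\{\xi_t\in F_x\}$ by the event that a dual walk from $B(rx,\ell)$ leaves $B(rx,2\ell)$. Given $\eta$, the enlarged events are independent. Those around which $\eta$ is $\alpha$-regular have probability at most $2\epsilon$. If $\eta$ is regular around half of the $k$ points, we get the first term.

Otherwise, there are $\lceil k/2\rceil$ cubes $\Delta_i$ of side $s$, near distinct points, in which the density of $\eta$ deviates from $\alpha$ by more than $\delta$, with signs $\sigma_i$. There are at most $(C\ell^d)^k$ choices for these. Put $v=\ell^{2-d}g(X)+s^{2-d}$, and apply \eqref{eq:gauss} under $\mu_\alpha$ to $\phi=\lambda s^{-d}\sum_i\sigma_i\one_{\Delta_i}$. Each choice has probability at most $\exp(-\lambda\delta k/2+C\lambda^2kv)$. Take $\lambda=c\delta/v$, which is at most $s^d$.
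\end{proof}

\subsection{Renormalization scheme}
We need three deterministic facts.

\begin{lemma}\label{lem:menger}
Let $X,Y$ be subsets of a cube. Suppose that on each of them some coordinate takes at least $k$ values. Then the cube contains $k$ disjoint paths from $X$ to $Y$.
\end{lemma}
\begin{proof}
Delete fewer than $k$ sites. Some coordinate hyperplane through a site of $X$ is intact, and so is one through a site of $Y$. Either they intersect, or they are parallel and joined by an intact line. Apply Menger's theorem.
\end{proof}

\begin{lemma}\label{lem:top}
Let each site be good or bad. Suppose that no $*$-path of bad sites in $B(N+D)$ has diameter at least $D$. Then some connected set of good sites in $B(N+D)$ meets every $*$-path in $B(N)$ of diameter at least $D$.
\end{lemma}
\begin{proof}
Fill the holes of each bad $*$-cluster of $B(N+D)$, and keep the maximal filled sets that meet $B(N)$. Each has diameter less than $D$. Its exterior $*$-boundary is good, avoids the other filled sets, and is connected \cite{Ti13}. A $*$-path in $B(N)$ of diameter at least $D$ therefore contains an uncovered site. Any two uncovered sites of $B(N)$ can be joined through good sites, by rerouting a path along these boundaries.
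\end{proof}

\begin{lemma}\label{lem:skeleton}
\begin{enumerate}
\item[(a)] For each $N$ there are at most $C^{2^N}$ sets $X$, with $|X|=2^N$ and $g(X)\le C$, such that every $*$-path from $0$ to $S(3^N)$ contains one of them.
\item[(b)] For large $D$ there are at most $C^D$ sets $X$, with $cD\le|X|\le D$, such that every $*$-path from $0$ to $S(D)$ contains one of them. They satisfy $g(X)\le C$ if $d\ge4$, and $g(X)\le C\log D$ if $d=3$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take integers $m_0=1$ and $2m_j<m_{j+1}\le3m_j$. Consider a $*$-path from $x$, stopped when it first hits $S(x,m_{j+1})$, at a point $y$. Extract its initial piece up to $S(x,m_j)$, and its reversed final piece from $y$ up to $S(y,m_j)$. These pieces are at distance at least $m_{j+1}-2m_j$.

Iterate from level $N$ down to level 0, and let $X$ consist of the $2^N$ starting points. There are at most $\prod_{j\le N}(C3^{jd})^{2^{N-j}}\le C^{2^N}$ possibilities, and
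\[
g(X)\le\sum_{j<N}2^j(m_{j+1}-2m_j)^{2-d}.
\]
The choice $m_j=3^j$ gives (a).

For (b), take $m_{j+1}=2m_j+\lceil m_j/(j+1)^2\rceil$, so that $2^j\le m_j\le C2^j$. Choose $N$ with $\log D\le2^N<2\log D$. The sum above is at most $C$ if $d\ge4$, and at most $CN^3\le C\log D$ if $d=3$. Apply the construction from the first visit to $S(4im_N)$, for each $0\le i\le D/(5m_N)$, and take the union. These visits can be chosen in at most $(CD)^{CD/m_N}\le C^D$ ways. Groups $i\ne i'$ are at distance at least $2|i-i'|m_N$, which gives the bounds on $g(X)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}
Throughout this section, $w=w_T=L^{6d^2}$ and $\varepsilon_T=\exp(-\log^3T)$.

\subsection{Absorption of the error terms}
\begin{lemma}\label{lem:twopoint}
Let $a>\alpha_c$, let $T$ be large, and suppose that $\alpha(x)\ge a$ for all $x$. If $|u-v|\le12L$ and $V\supseteq B(u,21L)$, then
\[
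\P\big(u\lra v\text{ in }B(u,20L)\mid\omega_{V^c}\big)\ge L^{-3d^2}.
\]
\end{lemma}
\begin{proof}
Fix $a'\in(\alpha_c,a)$. For each $n\ge1$, some $x\in S(n)$ has $\mu_{a'}(0\lra x\text{ in }B(n))\ge cn^{1-d}$. By symmetry we may take $x_1=n$. By reflection and positive association, $0$ and $2ne_1$ are connected in $B(n)\cup B(2ne_1,n)$ with probability at least $cn^{2-2d}$. Odd distances cost one more open site. Joining $d$ such connections gives $\mu_{a'}(u\lra v\text{ in }B(u,20L))\ge cL^{-2d^2}$. Conclude by \eqref{eq:compare} and \eqref{eq:cond}.
\end{proof}

\begin{lemma}\label{lem:absorb}
Let $\alpha_c<a\le\alpha(x)\le b$ for all $x$. Let $T$ be large, and suppose that
\begin{equation}\label{eq:window}
\nu_{b,T}\big(B(L)\nlra S(w)\big)\ge\varepsilon_T .
\end{equation}
Let $E=\{U\lra W\text{ in }D\}$ be local, with $\dist(U,W)\ge2w$. Let $\phi:\Z^d\to(0,1]$ satisfy $\phi(x)\le e^{|x-y|/w}\phi(y)$ for all $x,y$. Then, with $\Theta=\sum_x\phi(x)J_x+\sum_{x\notin D}\phi(x)$,
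\[
\sum_x\phi(x)\cE_x\le T^{-2}\Theta,\qquad\sum_x\phi(x)I_x\le2L^{d+1}\Theta .
\]
\end{lemma}
\begin{proof}
Let $A$ be an animal such that $V=\bigcup_{z\in A}B(z,2w)$ is contained in $D$. We claim that
\begin{equation}\label{eq:animal}
\P(\Piv(\bar A))\le\exp(C|A|\log^3T)\sum_{y\in V}I_y .
\end{equation}

First consider $\Piv(\bar A)\setminus E$. Take a path from $U$ to $W$ in $(\xi\cup\bar A)\cap D$, and let $u,v$ be its first and last sites in $\bar A$. Then the following increasing event $E_{uv}$ occurs: $u$ lies in $U$ or has a neighbor connected to $U$ in $D$, and likewise for $v$ and $W$.

We can go from $u$ to $v$ through points of $A$, in at most $|A|+1$ steps of length at most $11L$. Let $G$ be the intersection of the corresponding events of Lemma \ref{lem:twopoint}. By Lemma \ref{lem:fkg}, $\P(G\mid\omega_{V^c})\ge L^{-6d^2|A|}$. Apply Lemma \ref{lem:glue}(a) with $E'=E\cup E_{uv}$, and sum over $u,v\in\bar A$.

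Next consider $\Piv(\bar A)\cap E$. Let $G$ be the event that $B(z,L)\nlra S(z,w)$ for all $z\in\bar A\cap L\Z^d$. By \eqref{eq:window}, \eqref{eq:cond} and Lemma \ref{lem:fkg}, $\P(G\mid\omega_{V^c})\ge(\varepsilon_T/2)^{C|A|}$. On $G$, no open path of diameter at least $2w$ meets $\bar A$. So Lemma \ref{lem:glue}(b) applies with $E'=\{\xi\setminus\bar A\in E\}$. This proves \eqref{eq:animal}.

If $V\not\subseteq D$, we bound $\P(\Piv(\bar A))$ by 1. Summing over animals of each size $j$,
\[
\cE_x\le\sum_{j\ge1}e^{-\rho j/2}\sum_{y\in B(x,3wj)}(I_y+\one_{y\notin D}).
\]
Hence $\sum\phi\,\cE_x\le e^{-\rho/3}(\sum\phi I_x+\sum_{D^c}\phi)$. On the other hand, \eqref{eq:inf} gives $\sum\phi I_x\le L^{d+1}\sum\phi J_x+\sum\phi\,\cE_x$. Since $\cE<\infty$, the lemma follows.
\end{proof}

\subsection{Existence of large clusters}\label{ss:exist}
\begin{proposition}\label{prop:exist}
For every $b\in(\alpha_c,1)$, the inequality \eqref{eq:window} fails for an unbounded set of $T$.
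\end{proposition}
\begin{proof}
Suppose not. Fix $a\in(\alpha_c,b)$ and $\delta=(b-a)/10$. Fix a large $T_0$ with $\delta_{T_0}\le\delta$, such that \eqref{eq:window} holds for all $T\ge T_0$.

\medskip\noindent\emph{Step 1: transfer to a fixed horizon.}
Let $E=\{B(k)\lra S(n)\}$, with $k\le n/2$, and consider densities in $[a,b]$. If $4w_T\le n$, then Lemma \ref{lem:absorb}, with $\phi=1$ and $D=\Z^d$, and Proposition \ref{prop:diff} give $|\partial_T\Phi|\le|\delta_T'|\partial_\alpha\Phi$. If $4w_T>n$, then \eqref{eq:err} gives $\cE\le e^{-\rho/2}$. Integrate as in \eqref{eq:compare}. For large $n$, $\alpha\in[a+\delta,b-\delta]$ and $T\in[T_0,\infty]$, we obtain
\begin{equation}\label{eq:transfer}
\nu_{\alpha-\delta,T_0}(E)-e^{-n^c}\le\nu_{\alpha,T}(E)\le\nu_{\alpha+\delta,T_0}(E)+e^{-n^c}.
\end{equation}
In particular, $\nu_{a+2\delta,T_0}$ percolates.

In Steps 2--5 the horizon is $T_0$, all densities lie in $[a,b]$, and constants may depend on $T_0$. Write $U\Rightarrow W$ in $D$ if a path in $(\xi\cap D)\cup U$ joins $U$ to $W$. For disjoint $U$ and $W$, this is the ordinary connection event from the set formed by $U$ and its neighbors.

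Suppose that $\dist(U,W)>2w$ and $B(z,2k)\subseteq D$. Apply Lemma \ref{lem:absorb} to this event, with $\phi(x)=\exp(-\dist(x,B(z,k))/w)$. Since $J_x\le C$, we get
\begin{equation}\label{eq:localJ}
\sum_{x\in B(z,k)}(\cE_x+I_x)\le C\sum_{x\in B(z,2k)}J_x+Ce^{-ck}.
\end{equation}

\medskip\noindent\emph{Step 2: an initial estimate.}
Let $\lambda=3d$. A \emph{facet} of $B(n)$ is a set $\{y\in B(n):|y_i|=n,\ \sigma_jy_j\ge0\text{ for all }j\}$, where $i$ is an axis and $\sigma\in\{\pm1\}^d$. For integers $m\ge h^3$, call $(m,h,\alpha)$ \emph{effective} if
\[
\nu_{\alpha,T_0}\big(\pi\Rightarrow F+B(m)\text{ in }B(2\lambda m)\big)\ge1-e^{-h}
\]
for every facet $F$ of $B(\lambda m)$ and every path $\pi\subseteq B(m)$ from $0$ to $S(m)$. We claim that, for every $h$, the triple $(m,h,a+3\delta)$ is effective for all large $m$.

By ergodicity, symmetry and the square-root trick, there is $r$ with the following property. At densities at least $a+2\delta$ and for $m\ge r$, the box $B(r)$ is connected in $B(\lambda m)$ to any given facet with probability at least $1-e^{-h}/2$.

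Let $E$ be the event in the definition above. For each $x\in\pi$, the event $E'=\{\xi\cup B(x,r)\in E\}$ then has probability at least $1-e^{-h}/2$. Apply Lemma \ref{lem:glue}(a) with $V=B(x,r)$ and $G=\{V\subseteq\xi\}$. We can take $q=q(r)>0$, since $G$ occurs if the columns in $V$ have no arrows and only marks of color 1. Summing over $x\in\pi$ and using \eqref{eq:localJ},
\[
m\,(1-\Phi-e^{-h}/2)\le C(r)\,(\partial_\alpha\Phi+e^{-cm}).
\]
Integrating over $[a+2\delta,a+3\delta]$ proves the claim.

\medskip\noindent\emph{Step 3: one move.}
Let $m$ be large and $1\le h\le m$. Let $U$ be finite and connected, with diameter at least $2m$. Let $\dist(U,W)\ge m$, let $D\supseteq B(z,8\lambda m)$ be finite, and put $\mathbb B=B(z,4\lambda m)$. Let $Q\subseteq B(z,2\lambda m)$. Suppose that, for every $x\in Q$ and every path $\pi\subseteq B(x,m)$ from $x$ to $S(x,m)$,
\begin{equation}\label{eq:hyp}
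\P(\pi\Rightarrow W\text{ in }\mathbb B)\ge1-e^{-h}.
\end{equation}
Let $\P_\epsilon$ be obtained from $\P$ by raising the densities in $B(z,8\lambda m)$ by $\epsilon$. We claim that
\begin{equation}\label{eq:move}
\P_\epsilon(U\Rightarrow W\text{ in }D)\ge\P(U\Rightarrow Q\text{ in }D)-Ce^{-c\epsilon h}.
\end{equation}

Work under $\P_u$, $0\le u\le\epsilon$, for which \eqref{eq:hyp} still holds. Put $E=\{U\Rightarrow W\text{ in }D\}$ and $H=\{U\Rightarrow Q\text{ in }D\}\setminus E$. Explore the component $\cC$ of $U$ in $(\xi\cap D)\cup U$. To query a site, reveal the columns visited by its lineage. Let $\mathcal S$ be the set of revealed columns. The exploration determines $H$. On $H$, it also determines a choice of a path $\pi\subseteq\cC$ as in \eqref{eq:hyp}.

Let $\mathcal W$ be the set of sites connected to $W$ in $\mathbb B$. Let $\partial\mathcal W$ consist of the closed sites of $\mathbb B$ that lie in $W$ or have a neighbor in $\mathcal W$. Let $\Sigma$ be the set of sites of $\partial\mathcal W$ whose lineage visits $\mathcal S$.

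Resample the columns in $\mathcal S$, and call the result $\omega'$. Given the exploration, $\omega'$ has law $\P_u$. For each site of $\Sigma$, consider the first column of $\mathcal S$ on its lineage. Given $\omega$, with probability at least $c^{|\Sigma|}$ these columns have in $\omega'$ no arrows and only marks of color 0. Then all of $\partial\mathcal W$ remains closed, so only sites of $\mathcal W$ can be connected to $W$ in $\mathbb B$.

On $H$, the path $\pi$ avoids $W\cup\mathcal W$ and has no neighbor in $\mathcal W$. The event in \eqref{eq:hyp} then fails for $\omega'$. Hence $\P_u(H,|\Sigma|\le K)\le c^{-K}e^{-h}$. With $K=c'h$ for a small $c'$, this yields
\begin{equation}\label{eq:contacts}
c'h\,\big(\P_u(H)-e^{-h/2}\big)\le\E_u[\,|\Sigma|\,;E^c].
\end{equation}

If $y\in\Sigma$, its lineage shares a column with that of a queried site $y'$, which is adjacent to $\cC$. By Lemma \ref{lem:local}, both $y$ and $y'$ lie in the connected set $\bar A_y$. So on $E^c$ the event $\Piv(\bar A_y)$ occurs, unless $\bar A_y\not\subseteq D$. The exception forces $|A_y|\ge cm$. By Lemma \ref{lem:local} and \eqref{eq:localJ}, the right side of \eqref{eq:contacts} is at most
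\[
C\sum_{y\in\mathbb B}\cE_y+Ce^{-cm}\le C\frac{d}{du}\P_u(E)+Ce^{-cm}.
\]
Finally, $\P_u(H)\ge\P(U\Rightarrow Q\text{ in }D)-\P_u(E)$. Integrating the resulting differential inequality gives \eqref{eq:move}.

\medskip\noindent\emph{Step 4: corridors.}
Let $(m,h,\alpha)$ be effective, with $m$ large. Let $z_0,\dots,z_k$ be a self-avoiding path of the lattice $m\Z^d$, and put $D=\bigcup_jB(z_j,8\lambda m)$. Let $U$ be finite and connected, with diameter at least $2m$ and $\dist(U,z_0)\le m$. We claim that
\begin{equation}\label{eq:corridor}
\nu_{\alpha+\epsilon,T_0}\big(U\Rightarrow B(z_k,2\lambda m)\text{ in }D\big)\ge1-Cke^{-c\epsilon h}.
\end{equation}

Let $Q_j\subseteq B(z_j,2\lambda m)$ be the box centered at $z_j$ whose half-side in direction $i$ is
\[
\big(\lambda+2+3[(j-i)\bmod d]\big)m.
\]
Let $W_j$ be the same box with all half-sides reduced by $m$.

Given $x\in Q_j$, choose the facet $F$ of $B(\lambda m)$ with axis $i\equiv j+1\pmod d$, and with signs pointing from $x$ toward $z_{j+1}$. Consider a point of $x+F+B(m)$. In direction $i$, its distance from $z_{j+1}$ is at most $(\lambda+1)m$. In any other direction, that distance exceeds the half-side of $Q_j$ by at most $2m$. So $x+F+B(m)\subseteq W_{j+1}$, and \eqref{eq:hyp} holds for $z_j$, $Q_j$ and $W_{j+1}$.

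If $U$ meets $Q_{j+1}$, then $U\Rightarrow Q_{j+1}$ trivially. Otherwise $\dist(U,W_{j+1})\ge m$, and \eqref{eq:move} applies. Note that $U$ meets $Q_0$, and that each site lies in at most $C$ of the boxes $B(z_j,8\lambda m)$. Using \eqref{eq:move} successively, with increments $\epsilon/C$, proves \eqref{eq:corridor}.

\medskip\noindent\emph{Step 5: improving the estimate.}
Let $(m,h,\alpha)$ be effective, with $h$ large. Put $M=h^3$ and $m'=Mm$. We claim that $(m',h^2,\alpha+h^{-1/2})$ is effective.

Fix $\pi$ and $F$ at scale $m'$. The facet $F$ contains a point $y=\pm\lambda m'e_i$. Apply Lemma \ref{lem:menger} in the cube $m\Z^d\cap B((\lambda+1)m')$. It gives $M$ disjoint lattice paths, each of length at most $CM^d$, from points within distance $m$ of $\pi$ to points of $B(y,m'/2)$. By \eqref{eq:corridor}, each of the corresponding corridors joins $\pi$ to $F+B(m')$ in $B(2\lambda m')$, except with probability $CM^de^{-c\sqrt h}\le1/2$.

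Intersect each of these failure events with the event that no trajectory started in its corridor at time 0 moves farther than $m$. Each column then affects at most $C$ of the events. By Finner's generalized H\"older inequality \cite{Fi92}, the probability that all of them occur is at most the product of their probabilities raised to the power $1/C$. So all corridors fail with probability at most
\[
2^{-M/C}+C(m')^de^{-m}\le e^{-h^2}.
\]

\medskip\noindent\emph{Step 6: conclusion.}
Start from Step 2 with a large $h_0$, and iterate Step 5. We get effective triples $(m_j,h_j,a+4\delta)$ with $m_j\to\infty$, $m_{j+1}\le m_j^2$ and $m_j/h_j^3$ constant.

Now let $T\to\infty$, and choose $j$ with $m_j<L\le m_{j+1}$, so that $m_j\ge T$. Apply \eqref{eq:corridor} with $U=B(m_j)$, $\epsilon=\delta$ and a straight corridor of $w_T$ steps. This gives
\[
\nu_{a+5\delta,T_0}\big(B(L)\nlra S(w_T)\big)\le Cw_T\exp(-cT^{1/3}).
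\]
By \eqref{eq:transfer}, $\nu_{a+6\delta,T}(B(L)\nlra S(w_T))\le\exp(-T^c)$. This contradicts \eqref{eq:window}.
\end{proof}

\subsection{A giant cluster in a box}\label{ss:giant}
Let $M_n$ be the size of the largest cluster of $\xi\cap B(n)$.

\begin{proposition}\label{prop:giant}
If $\alpha_c<\beta'<\beta<1$, then $\limsup_n\mu_\beta(M_n)/|B(n)|\ge\theta(\beta')$.
\end{proposition}
\begin{proof}
Fix $b\in(\beta',\beta)$, and let $T\to\infty$ along values for which \eqref{eq:window} fails. Put $n=w^3$. In this proof, clusters are taken in $B(n)$. Let $\sigma=2^{k_*}$ be the largest power of two not exceeding $(n/3L)^d$. For $k\le k_*\le C\log T$, set
\[
K_k=B(n-2(k+1)w),\qquad\alpha_k=b+k/T.
\]

Let $E$ be an event saying that some cluster meets prescribed sets and has at least a prescribed size. A pair $(u,v)$, with $u\in B(n-20L)$ and $|u-v|\le12L$, is a \emph{bridge} if $E$ fails but would occur after adding the edge $uv$ to the lattice. Let $\alpha\geq b$. By Lemmas \ref{lem:glue}(a) and \ref{lem:twopoint}, the expected number of bridges is at most $CL^{3d^2+2d}\sum_xI_x$. Let $\mathcal M(E)$ be the event that there are at least $\frac12w(3L)^{-d}$ bridges. By \eqref{eq:inf}, \eqref{eq:err} and the choice of $w$,
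\begin{equation}\label{eq:bridges}
\nu_{\alpha,T}(\mathcal M(E))\le L^{-d^2}\partial_\alpha\nu_{\alpha,T}(E)+e^{-\rho/2}.
\end{equation}

\emph{Doubling the volume.} For $U\subseteq B(x,L)$, let $E_k(U,x)$ be the event that a cluster with at least $2^k$ sites meets both $U$ and $S(x,w)$. Let $G_k$ be the event that $E_k(B(y,L),y)$ occurs for all $y\in K_k$, and set $p_k=\nu_{\alpha_k,T}(G_k^c)$. Then $p_0\le|B(n)|\varepsilon_T$.

Let $k<k_*$ and $x\in K_{k+1}$. Suppose that $G_k$ and $E_k(U,x)$ occur, but $E_{k+1}(U,x)$ does not. Let $\cC$ be a cluster realizing $E_k(U,x)$. Some coordinate takes at least $w/2$ values on $\cC\cap K_k$. Since $|\cC|<\sigma$, the set
\[
Y=\{y\in K_k:B(y,L)\cap\cC=\varnothing\}
\]
has at least $n^d$ points. By Lemma \ref{lem:menger}, there are at least $w/2$ disjoint paths from $\cC$ to $Y$ in $K_k$.

Let $y$ be the first point of $Y$ on such a path. Some $u\in\cC$ is at distance $L+1$ from $y$. By $G_k$, some $v\in B(y,L)$ lies in another cluster of size at least $2^k$. So $(u,v)$ is a bridge for $E_{k+1}(U,x)$. Each bridge arises from at most $(3L)^d$ points $y$, so $\mathcal M(E_{k+1}(U,x))$ occurs.

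Write $f(\alpha)=\nu_{\alpha,T}(E_{k+1}(U,x)^c)$. By \eqref{eq:bridges} and monotonicity, for $\alpha\ge\alpha_k$,
\[
f\le-T^{-2}f'+\nu_{\alpha_k,T}(E_k(U,x)^c)+p_k+e^{-\rho/2}.
\]
Integrating over an interval of length $1/T$,
\begin{equation}\label{eq:double}
\nu_{\alpha_{k+1},T}(E_{k+1}(U,x)^c)\le\nu_{\alpha_k,T}(E_k(U,x)^c)+p_k+2e^{-\rho/2}.
\end{equation}
With $U=B(x,L)$, this gives $p_{k+1}\le T^C(p_k+e^{-\rho/2})$. Hence $p_k\le T^{C\log T}\varepsilon_T\le1/T$ for all $k\le k_*$. With $U=\{x\}$, \eqref{eq:double} and \eqref{eq:compare} then give
\begin{equation}\label{eq:big}
\nu_{\alpha_{k_*},T}(x\text{ lies in a cluster of size at least }\sigma)\ge\theta(\beta')-o(1),\qquad x\in K_{k_*}.
\end{equation}

\emph{Merging.} Let $\mathcal N$ be the event that two distinct clusters have size at least $\sigma$. On $\mathcal N\cap G_{k_*}$, let $\cC$ be a largest cluster, and let $\cC'$ be another one of size at least $\sigma$. Since $|B(n)\setminus K_{k_*}|=o(\sigma)$, Lemma \ref{lem:menger} gives $w$ disjoint paths from $\cC$ to $\cC'$ in $K_{k_*}$.

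On each path, take the first $y$ such that $y\in\cC'$ or $B(y,L)\cap\cC=\varnothing$. As before, this yields a bridge from $\cC$ to another cluster of size at least $\sigma$. So $\mathcal M(\{M_n\ge j\sigma\})$ occurs for $j=\lfloor M_n/\sigma\rfloor+1\le CL^d$.

Sum \eqref{eq:bridges} over $j$, and average over $\alpha\in[\alpha_{k_*},\alpha_{k_*}+1/T]$. For some $\alpha$ in this interval,
\[
\nu_{\alpha,T}(\mathcal N)\le p_{k_*}+CL^d(TL^{-d^2}+e^{-\rho/2})=o(1).
\]
With \eqref{eq:big}, this gives $\nu_{\alpha,T}(M_n)\ge(\theta(\beta')-o(1))|B(n)|$. Since $\alpha+\delta_T\le\beta$, we conclude by applying \eqref{eq:compare} to the events $\{M_n\ge i\}$.
\end{proof}

\subsection{Local uniqueness}\label{ss:unique}
We now prove Theorem \ref{thm:main}. Fix a continuity point $\beta\in(\alpha_c,a)$ of the monotone function $\theta$, and write $\vartheta=\theta(\beta)>0$. Fix $k\in\mathbb N$ and $\delta>0$ such that
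\[
\beta+6\delta\le a,\qquad\mu_{\beta+6\delta}(0\lra S(k))<\tfrac43\vartheta.
\]
Regularity will refer to this $\delta$.

\medskip\noindent\emph{Step 1: a dense cluster.}
For large $n$, put $r=\lfloor n/2\rfloor$ and define the \emph{tiles} $\Lambda_z=rz+[0,r)^d$, $z\in\Z^d$. Consider two events.
\begin{itemize}
\item $G_z^+$: some cluster of $\xi\cap B(rz,n)$ has more than $\frac23\vartheta r^d$ sites in each $\Lambda_{z'}$ with $|z'-z|\le1$.
\item $G_z^-$: at most $\frac43\vartheta r^d$ sites of $\Lambda_z$ are connected to distance $k$.
\end{itemize}
The first is increasing and the second is decreasing. If both hold at two neighboring points, the two clusters provided by $G^+$ intersect.

The ergodic theorem gives $\mu_{\beta+6\delta}(G_0^-)\to1$. By Proposition \ref{prop:giant} and continuity at $\beta$, we have $\mu_\beta(M_n)\ge(\vartheta-o(1))|B(n)|$ along a sequence of $n$. Apart from the case $M_n\le|B(j)|$, the largest cluster consists of sites connected to distance $j$. The density of such sites tends to $\vartheta$ as $j\to\infty$. So, along the sequence, the expected number of sites of $B(n)$ that are connected to infinity but lie outside the largest cluster is $o(n^d)$. The ergodic theorem now gives $\mu_\beta(G_0^+)\to1$.

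By Lemma \ref{lem:quenched}, the event $F=(G_0^+\cap G_0^-)^c$ satisfies the hypothesis of Lemma \ref{lem:joint}, with $\alpha=\beta+3\delta$, $\ell=3r$ and $\epsilon\to0$ along the sequence.

Take $\xi^0\sim\mu_{\beta+3\delta}$, and run the voter model for a short time $h\le1$. Let $O$ be the set of sites that attempt an update. It is an i.i.d.\ set, independent of $\xi^0$. Call $z$, or $\Lambda_z$, \emph{calm} if $O\cap B(rz,10r)=\varnothing$. Call it \emph{good} if it is calm and $\xi^0\in G_z^+\cap G_z^-$, and \emph{bad} otherwise.

Let $X$ be a set from Lemma \ref{lem:skeleton}(a). If all its points are bad, then half of them fail $G^+\cap G^-$, or half of them are not calm. By Lemma \ref{lem:joint} and the finite range of dependence of calmness, this has probability at most $(\epsilon')^{|X|}$. We can make $\epsilon'$ as small as we like by taking $n$ large and then $h$ small. We fix $n$, $r$ and $h$ so that
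\begin{equation}\label{eq:badpath}
\P\big(\text{a bad $*$-path joins $0$ to }S(3^N)\big)\le2^{-2^N},\qquad N\ge1.
\end{equation}

By Borel--Cantelli, almost surely only finitely many bad $*$-circuits in $\Z^2\times\{0\}^{d-2}$ surround the origin. So this plane contains an infinite good path, and $\xi^0$ percolates in $\Z^2\times[-n,n]^{d-2}$. This proves the slab statement.

Let $G(m)$ be the following event. There is a connected set $\cK\subseteq(\xi^0\setminus O)\cap B(2m)$ such that every path in $B(3m/2)$ of diameter at least $\sqrt m$ meets a calm tile that intersects $\cK$. Apply \eqref{eq:badpath} and Lemma \ref{lem:top} with $D=\lceil m^{1/3}\rceil$, and let $\cK$ be the union of the clusters provided by $G^+$ along the good set. For large $m$ this gives
\begin{equation}\label{eq:G}
\P(G(m))\ge1-e^{-m^c}.
\end{equation}
Note that $G(m)$ is increasing in $\xi^0$ and decreasing in $O$.

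\medskip\noindent\emph{Step 2: all large clusters join the dense one.}
Let $\xi$ be the configuration after time $h$. We claim that, for every deterministic $\xi^0$,
\begin{equation}\label{eq:flood}
\P_{\xi^0}\big(G(m),\ \xi\notin\cU(m)\big)\le Cm^de^{-c\sqrt m}.
\end{equation}

In each tile that meets $\xi^0$, fix a nearest-neighbor spanning tree rooted at a site of $\xi^0$. Call the tile \emph{flooded} if the following happens during the time $h$. No site outside the tile copies a site of the tile. The root attempts no update. Every other site of the tile attempts exactly one update, in which it copies its parent, after any update of that parent. A flooded tile is entirely open in $\xi$, and it has no effect on other tiles.

Delete the updates inside flooded tiles, and condition on the remaining updates $\omega^-$. Consider the tiles that meet $\xi^0$ and are involved in no update of $\omega^-$. They are flooded independently, each with probability at least $q=q(r,h)>0$. No other tile can be flooded. Moreover, $\xi$ on a tile is determined by $\omega^-$ and by whether that tile is flooded.

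If $G(m)$ holds, it also holds for $\omega^-$. In that case choose $\cK$ as a function of $\omega^-$. Then $\cK\subseteq\xi$, and for large $m$ it meets $B(m/2)$ and has diameter at least $2m$. Call a tile a \emph{trap} if it is calm for $\omega^-$ and intersects $\cK$.

For $x\in B(m)$, explore the cluster of $x$ in $\xi\cap B(3m/2)$ site by site. Reveal whether a tile is flooded when one of its sites is first examined. If $x$ is connected to distance $m/(20d)$, at least $c\sqrt m$ traps are revealed. If one of them is flooded, then $x$ is connected to $\cK$ in $B(2m)$. So $x$ violates $\cU(m)$ with probability at most $(1-q)^{c\sqrt m}$. This proves \eqref{eq:flood}.

Now let $\ell=2m$ and $\alpha\ge a$. Apply Lemma \ref{lem:quenched} to the increasing function $f(\xi^0)=\P_{\xi^0}(G(m))$. Since $\alpha-3\delta\ge\beta+3\delta$, the bounds \eqref{eq:G} and \eqref{eq:flood} give $c_0\in(0,\frac1{10d})$ such that, for all large $m$,
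\begin{equation}\label{eq:quenchedU}
\P_\eta\big(\xi_{\sqrt\ell+h}\notin\cU(m)\big)\le\exp(-\ell^{c_0})\qquad\text{for all $\alpha\ge a$ and all $\alpha$-regular }\eta .
\end{equation}

\medskip\noindent\emph{Step 3: the rate.}
From now on, $n$ is the variable in \eqref{eq:main}, and is large. Take an even $m$, and put $\ell=2m$. If $d\ge4$, let $m$ be a large constant. If $d=3$, choose $m$ so that $\log n\le\ell^{1-c_0}\le2\log n$.

Call $z\in\Z^d$ \emph{good} if the translate of $\cU(m)$ by $mz/2$ occurs. For neighboring good points, the two clusters given by $\cU(m)$ intersect. Put $N=\lceil3n/m\rceil$ and $D=\lfloor n/(100dm)\rfloor$.

Suppose that no bad $*$-path in $B(N+D)$ has diameter at least $D$. The clusters along the good set of Lemma \ref{lem:top} then lie in a single cluster of $\xi\cap B(2n)$. That cluster meets $B(n/2)$ and has diameter at least $2n$. An open path from a site of $B(n)$ to distance $n/(20d)$ passes within $m/2$ of $mz/2$, for some $z$ in the good set. By $\cU(m)$ at $z$, the path belongs to the same cluster. Thus $\cU(n)$ occurs.

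Combining Lemma \ref{lem:skeleton}(b), Lemma \ref{lem:joint} and \eqref{eq:quenchedU},
\[
\mu_\alpha(\cU(n)^c)\le Cn^dC^D\max_X\Big[(2e^{-\ell^{c_0}})^{cD}+(C\ell^d)^D\exp\Big(-\frac{cD}{\ell^{2-d}g(X)+s^{2-d}}\Big)\Big].
\]
Here $s^{2-d}\le\ell^{-c_0}$. Also $\ell^{2-d}g(X)\le C\ell^{-c_0}$; for $d=3$ this holds because $g(X)\le C\log n\le C\ell^{1-c_0}$. The constants do not depend on $\ell$. For large $\ell$, the right side is therefore at most $Cn^d\exp(-cD\ell^{c_0})$. In both cases $D\ell^{c_0}\ge c\psi(n)$. This proves \eqref{eq:main}. \qed

\section{Proof of Corollary \ref{cor:main}}
(i) By Borel--Cantelli, $\cU(n)$ holds for all large $n$, so the infinite cluster is unique. Suppose that $0\lra S(n)$ and that $\cU(j)$ holds for all $j\ge n$. If $0\lra S(j)$, then $0$ belongs to the cluster given by $\cU(j+1)$, so $0\lra S(j+1)$. Hence $0\lra\infty$. Uniformly in $\alpha\in[a,1]$, for any $a>\alpha_c$, we thus have
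\begin{equation}\label{eq:trunc}
\mu_\alpha(0\lra S(n),\ 0\nlra\infty)\le\sum_{j\ge n}\mu_\alpha(\cU(j)^c)\le Ce^{-c\psi(n)}.
\end{equation}

(ii) The function $\theta_n(\alpha)=\mu_\alpha(0\lra S(n))$ is a polynomial of degree at most $|B(n)|$, as one sees by conditioning on the coalescence classes. By \eqref{eq:trunc}, $|\theta_n-\theta_{n+1}|\le Ce^{-c\psi(n)}$ on $[a,1]$. By Markov's inequality for polynomials, each derivative multiplies this bound by at most $Cn^{2d}$. So all derivatives of $\theta_n$ converge uniformly on $[a,1]$.

(iii) The shape theorem of \cite{DRS14} and the quenched invariance principle of \cite{PRS16} hold for any family of measures on $\{0,1\}^{\Z^d}$ that satisfies conditions P1--P3 and S1--S2 of those papers. The walk in \cite{PRS16} picks a uniform neighbor and moves there if it is open. We check the conditions on $(a,1)$, for any $a>\alpha_c$.

Conditions P1 and P2 are translation invariance with ergodicity, and stochastic monotonicity. Condition P3 concerns two increasing, or two decreasing, events in boxes of radius $10j$ whose centers are at distance at least $Kj$, with $K$ large. It asks that they decouple after multiplying the density by $(1+K^{-\chi})^{\pm1}$, with an error at most $\exp(-e^{(\log j)^\epsilon})$ for large $j$, for some $\chi,\epsilon>0$. This follows from Corollary \ref{cor:decouple}.

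Condition S1 asks for two things, with probability at least $1-\exp(-(\log n)^{1+\epsilon})$. Some cluster of $\ell^1$-diameter at least $n$ must meet $B(n)$. All sites of $B(n)$ in clusters of $\ell^1$-diameter at least $n/10$ must be connected in $B(2n)$. Both hold on $\cU(n)$, so Theorem \ref{thm:main} gives S1. Condition S2 is positivity and continuity of $\theta$, which follows from (ii). \qed

\end{document}
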